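\documentclass{scrartcl}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\vec d}
\newcommand{\dgr}{d_{\mathrm{gr}}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title{The scaling limit of planar hypermaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
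\maketitle

\begin{abstract}
A planar hypermap is a map on the sphere whose faces are properly colored in black and white. The coloring orients the edges. The distance recorded by the slice decomposition is the directed one, which is not symmetric.

We consider large random hypermaps with regular critical weights on the degrees of both colors. We prove that the asymmetry disappears at the scale $n^{1/4}$, that the graph distance is asymptotically proportional to the directed distance, and that the hypermap converges to the Brownian sphere. This applies to all non-degenerate nonnegative weights with bounded face degrees, to uniform $m$-constellations for every $m$, and to uniform hypermaps. The proof rests on a law of large numbers for independent slices, and requires no exact enumeration of mixed boundaries.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General motivations}

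Le Gall \cite{LG13} and Miermont \cite{Mie13} proved that a uniform quadrangulation with $n$ faces, with distances divided by $n^{1/4}$, converges to a random metric space now called the Brownian sphere. The same limit is expected for every family of maps with the counting exponent of pure gravity. Hypermaps are among the most classical of these families. They are the Feynman diagrams of the two-matrix model, and they encode branched covers of the sphere as well as the Ising model on random maps.

Their enumeration is much better understood than their geometry. When a hypermap is explored from one of its vertices, the frontier meets faces of both colors in an arbitrary order. This is one reason for the interest in mixed boundaries, first counted in general by Eynard and Orantin \cite{EO05} and studied further in \cite{BC21,BCE26,BEL26,Lej26}. Our starting point is the last of these articles, in which Lejeune proposes to use slices to reach asymptotics and random surfaces. We determine here the scaling limit in the spherical case.

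\subsection{Lexicon and definitions}

A \emph{hypermap} is a map on the sphere in which every edge separates a black face from a white face. We always assume that it has at least two vertices. It is \emph{rooted} if an edge is marked, and \emph{pointed} if a vertex is marked. An \emph{$m$-constellation} is a hypermap whose black faces have degree $m$ and whose white faces have degrees divisible by $m$ \cite{BS00}.

We orient every edge so that its black face lies on its left. Each face is then a directed cycle, so every vertex is accessible in the sense of \cite{BEL26,Lej26}. The \emph{directed distance} $\dd(v,v')$ is the minimal length of a directed path from $v$ to $v'$.

We shall compare $\dd$ with a family of other distances. Fix $K\geq1$. Give each black face $f$ an array of costs $\omega_f(c,c')\in[1,\infty]$, indexed by the ordered pairs of distinct corners of $f$, with $\omega_f(c,c')\leq K$ whenever $c$ and $c'$ are neighbors along $f$. The arrays may be random. In that case they are independent given the hypermap, and the law of $\omega_f$ depends only on the degree of $f$ and is invariant under rotation. The \emph{local distance} $d_\omega(v,v')$ is the least cost of a journey from $v$ to $v'$ made of moves between two corners of a black face.

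The main example is the graph distance $\dgr$, for which the cost is $1$ between neighbors and $\infty$ otherwise. Another is first-passage percolation with independent identically distributed edge lengths in $[1,K]$. When all costs equal $1$, we get the hypergraph distance $d_\bullet$. We always have
\begin{equation}\label{eq:trivial}
d_\bullet\leq d_\omega\leq K\dgr\leq K\dd.
\end{equation}

It remains to describe the limit. Let $\be$ be a normalized Brownian excursion. Given $\be$, let $Z$ be the centered Gaussian process with covariance $\EE[Z_sZ_{s'}\mid\be]=\min_{[s,s']}\be$ for $s\leq s'$. Define a symmetric function by
$$
D^\circ(s,s'):=Z_s+Z_{s'}-2\max\Big(\min_{[s,s']}Z,\ \min_{[0,s]\cup[s',1]}Z\Big),\qquad s\leq s'.
$$
Let $D^*$ be the largest pseudo-distance on $[0,1]$ which is at most $D^\circ$ and which vanishes whenever $\be_s=\be_{s'}=\min_{[s,s']}\be$. The \emph{Brownian sphere} is the quotient $[0,1]/\{D^*=0\}$, endowed with $D^*$ and with the image of the Lebesgue measure.

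\subsection{Weights and generating series}

Let $t>0$ and $t_d^\circ,t_d^\bullet\geq0$, $d\geq1$, be real numbers. A hypermap $\mathfrak m$ with $V$ vertices has weight
$$
w(\mathfrak m):=t^{V}\prod_{f\text{ white}}t^\circ_{\deg f}\prod_{f\text{ black}}t^\bullet_{\deg f}.
$$
Its \emph{size} is either its number $V$ of vertices or its number $E$ of edges, the choice being made once and for all. We denote by $M_n$ a random rooted hypermap of size $n$, drawn with probability proportional to $w$. Limits are taken along the sizes for which a hypermap of positive weight exists.

Our assumption involves the usual series $x(z)=\sum_{i\geq-1}a_iz^{-i}$ and $y(z)=\sum_{i\geq-1}b_iz^i$ of \cite{AB25,Lej26}, except that $a_{-1}$ is kept as a free variable. Set $a_{-1}=u$ and $b_{-1}=1$. Define the other coefficients, as power series in $u$ and in a variable $\zeta$ marking faces, by
\begin{equation}\label{eq:system}
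a_i=\zeta\sum_{d\geq1}t_d^\bullet\,[z^{-i}]y(z)^{d-1},\qquad b_i=\zeta\sum_{d\geq1}t_d^\circ\,[z^{i}]x(z)^{d-1}\qquad(i\geq0).
\end{equation}
Finally, put $\psi(u,\zeta):=\zeta\sum_{d}t_d^\bullet\,[z^1]y(z)^{d-1}$. We say that the weights are \emph{regular critical} if there exists $u_c>0$ such that:
\begin{itemize}
\item[(R1)] $u_c=t+\psi(u_c,1)$ and $\partial_u\psi(u_c,1)=1$;
\item[(R2)] $\psi(u,\zeta)$ is finite for some $u>u_c$ and $\zeta>1$;
\item[(R3)] either finitely many $t^\bullet_d$ are nonzero or, at $(u,\zeta)=(u_c,1)$, there exists $z>0$ such that $y(z)$ is smaller than the radius of convergence of $\sum_dt^\bullet_dY^d$.
\end{itemize}
The first condition expresses criticality, and the other two express exponential tails.

\subsection{What was known before...}

\subsubsection{...about the methodology}

Bouttier, Di Francesco and Guitter \cite{BDG04} encoded pointed hypermaps by labeled trees, and Albenque and Bouttier \cite{AB25} developed the equivalent slice decomposition. For ordinary maps, such an encoding leads to the Brownian sphere through a rerooting argument of Le Gall \cite{LG13}. This argument joins two vertices by going down one geodesic and up another. In a hypermap, one of these two paths has the wrong orientation, so the argument breaks down.

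Curien and Le Gall \cite{CLG19} showed that local modifications of the distance on triangulations only multiply it by a constant, and Leh\'ericy \cite{Leh22} treated quadrangulations and general maps. They obtain the constant by subadditivity in a half-plane, then cut the finite map into thin bands. We borrow this plan. Their implementation relies on the exact law of the layers, which for hypermaps involves mixed boundaries.

We replace the layers by a discrete version of the special Markov property of the Brownian snake. Once the labeled tree is stopped at a given label and at one particular type, what hangs below is a sequence of independent slices with the same law. The boundary condition is confined to a layer of negligible thickness, which our paths avoid.

\subsubsection{...about the results}

Ordinary maps are the hypermaps whose black faces have degree $2$. For them, convergence to the Brownian sphere is known in great generality \cite{LG13,Mie13,BJM14,Abr16,Mar18,AA21}. Since hypermaps are in bijection with bipartite maps, \cite{Abr16} also describes uniform hypermaps for the distance $d_\bullet$.

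Carrance \cite{Car21} proved that $\dgr$ and $\dd$ are asymptotically proportional on Eulerian triangulations, and deduced their convergence. Her proof adapts \cite{CLG19} and uses the enumeration of alternating boundaries from \cite{BC21}. To our knowledge, this is the only family in the literature which has been treated when $\dd$ is not symmetric.

\subsection{Goals and outline of the article}

Our first result says that all the above distances agree at large scale.

\begin{thm}\label{th:dist}
Assume that the weights are regular critical. For every local distance $d_\omega$, there exists a constant $c_\omega\in(0,\infty)$ such that, in probability,
$$
n^{-1/4}\max_{v,v'\in M_n}\big|d_\omega(v,v')-c_\omega\,\dd(v,v')\big|\longrightarrow0.
$$
In particular, $n^{-1/4}\max_{v,v'}|\dd(v,v')-\dd(v',v)|\to0$ in probability.
\end{thm}

The second one identifies their common limit. We write $c_{\mathrm{gr}}$ for the constant attached to $\dgr$.

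\begin{thm}\label{th:sphere}
Assume that the weights are regular critical, and let $\gamma>0$ be given by Equation \eqref{eq:gamma}. Endow the vertex set of $M_n$ with the distance $\dgr/(c_{\mathrm{gr}}\gamma n^{1/4})$ and with the uniform probability measure. This space converges in distribution to the Brownian sphere, for the Gromov--Hausdorff--Prokhorov topology.
\end{thm}

Thus $\dd/(\gamma n^{1/4})$ is uniformly close to a distance which converges to that of the Brownian sphere.

\begin{cor}\label{cor:examples}
The conclusions of Theorems \ref{th:dist} and \ref{th:sphere} hold in the following cases.
\begin{enumerate}
\item Finitely many face weights are nonzero, and $t_p^\bullet t_q^\circ>0$ for some $p,q\geq2$ with $(p,q)\neq(2,2)$. The size is the number of edges. It may also be the number of vertices if $t_1^\circ=t_1^\bullet=0$ and $t_2^\circ t_2^\bullet<1$.
\item $M_n$ is a uniform rooted $m$-constellation with $n$ edges, for a fixed $m\geq2$.
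\item $M_n$ is a uniform rooted hypermap with $n$ edges.
\end{enumerate}
\end{cor}

Section \ref{sec:brw} turns slices into a branching random walk. The constant $c_\omega$ is constructed in Section \ref{sec:rows}, and Theorem \ref{th:dist} is proved in Section \ref{sec:finite}. We deduce Theorem \ref{th:sphere} and Corollary \ref{cor:examples} in Section \ref{sec:sphere}. The letters $C$ and $c$ denote positive constants whose values may change from line to line.

\section{A branching random walk for hypermaps}\label{sec:brw}

\subsection{A few reminders on slices}

We need the decomposition of \cite{BDG04,AB25} in a specific form, so we state it with a short proof. We identify a slice with the tree of its recursive decomposition.

\begin{Def}
Consider a finite ordered tree whose nodes are black or white and carry an integer, called their \emph{increment}. We require each node to be of one of the following kinds:
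\begin{itemize}
\item an \emph{up-step}, which is a black leaf of increment $1$ and weight $t$;
\item a \emph{down-step}, which is a white leaf of increment $-1$ and weight $1$;
\item a \emph{face} of degree $d\geq1$, which has $d-1$ children of the opposite color whose increments add up to its own. A black face has increment at most $1$ and weight $t_d^\bullet$. A white face has increment at least $0$ and weight $t^\circ_d$.
\end{itemize}
An \emph{up-node} is a black node of increment $1$. A \emph{slice} is such a tree whose root is an up-node, and its weight is the product of the weights of its nodes. It is \emph{trivial} if it is a single up-step.
\end{Def}

Read from left to right, the steps of a slice form a walk $L_0=0,L_1,\dots,L_m=1$. We call $0,\dots,m$ the \emph{positions}, $L_i$ the \emph{label} of the position $i$, and $-\min L$ the \emph{depth} of the slice. Each node $e$ spans an interval of positions $[e^-,e^+]$, and its increment is $L_{e^+}-L_{e^-}$. The \emph{level} of an up-node $e$ is $L_{e^-}$. The subtree rooted at an up-node is called a \emph{sub-slice}, and its depth is measured from the level of its root.

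Let us close a nontrivial slice into a hypermap. Draw each node $e$ as an edge, directed from $e^-$ to $e^+$ if it is black and from $e^+$ to $e^-$ if it is white. A face and its children form a directed cycle, which we fill with a polygon of the color of the face. These polygons make up a disk, bounded by the root and the steps.

Add a down-step between $m$ and $0$, forming a digon with the root, so that the positions now lie on a circle. Glue each up-step to the next down-step joining the same two labels. Finally, collapse the digon into a root edge, and orient the sphere so that black faces are on the left.

The steps have become a spanning tree. Two positions give the same vertex if and only if they have the same label and the walk does not go below this label on one of the two arcs joining them. We mark the vertex $\rho$ of minimal label.

In a pointed hypermap, call an edge \emph{geodesic} if $\dd(\rho,\cdot)$ increases by $1$ along it, and let $G$ be the number of geodesic edges.

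\begin{prop}\label{prop:bij}
Closing is a bijection between nontrivial slices and pointed hypermaps rooted at a geodesic edge. It multiplies the weight by $t$, and $\dd(\rho,i)=L_i-\min L$ for every position $i$. The heads of the up-steps are the vertices other than $\rho$, each appearing once. The slice has $G+1$ up-nodes, and $E+1$ nodes which are not down-steps.
\end{prop}

\begin{proof}
Labels increase by at most $1$ along each directed edge, and the spanning tree provides a directed path of length $L_i-\min L$ from $\rho$ to $i$. This gives the formula for distances. The weight and the counts are read on the construction.

Conversely, take a pointed hypermap rooted at a geodesic edge, and open this edge into a digon $f_0$. The edges outside a spanning tree $\mathfrak t$ form a dual spanning tree, which we root at $f_0$. We look for the trees $\mathfrak t$ such that cutting along $\mathfrak t$ produces a slice. There are two conditions. First, $\mathfrak t$ must consist of one ingoing geodesic edge at each vertex $v\neq\rho$. Second, since white faces have nonnegative increments, the dual tree must cross every other geodesic edge from right to left. In other words, $f_0$ must lie on the right of the cycle which such an edge forms with $\mathfrak t$.

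These conditions determine $\mathfrak t$ by induction on $\dd(\rho,v)$. Indeed, contract the part of $\mathfrak t$ spanning the vertices closer to $\rho$ than $v$. The geodesic edges entering $v$ become parallel edges, which cut the sphere into sectors. The second condition holds for these edges exactly when we select the one having the sector of $f_0$ immediately on its left. At the head of the root edge, this selects the right copy, which becomes the added down-step. The left copy becomes the root of the slice.
\end{proof}

\subsection{From slices to blocks}

The \emph{block} of an up-node consists of this node and of its descendants, stopped at the first up-nodes encountered. The latter are the \emph{slots} of the block. The block of an up-step is trivial and has no slot. A nontrivial block has $k\geq1$ slots and $k-1$ down-steps. By \eqref{eq:system}, the series $\psi(u,\zeta)$ counts nontrivial blocks, with $u$ marking slots.

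Give probability $t/u_c$ to the trivial block. To a block with $k\geq1$ slots, give the product of its face weights multiplied by $u_c^{k-1}$. By (R1), this is a probability distribution under which the mean number of slots is $1$. The variance $\sigma^2$ of this number is positive, since $t>0$. By (R2), the number of nodes of a block has an exponential moment.

Filling slots with independent blocks produces an almost surely finite random slice $S$, whose law $\PP$ is the weight divided by $u_c$. In particular, the total weight of slices is $u_c$. The up-nodes of $S$ form a critical Galton--Watson tree, which we call its \emph{skeleton}, and their levels form a branching random walk. Let $\nu(j)$ be the mean number of slots of level $j$ in the root block. This is a probability distribution on $\mathbb Z$ with an exponential moment.

\begin{lem}\label{lem:nu}
The distribution $\nu$ is symmetric, and $\nu(1)>0$.
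\end{lem}

\begin{proof}
A block with $k\geq1$ slots is a labeled $2k$-gon dissected into black and white faces. The label increases by $1$ along each directed side, and does not increase along the inner edges. The slots are the sides bordering white faces, while the root and the down-steps are the sides bordering black faces. We may therefore reroot the block at any of these last $k$ sides, and this preserves its probability.

Let $n_i$ be the number of slots of level $i$. The contour of the polygon is a closed walk, so $n_i$ is also the number of sides from label $i$ to label $i+1$ bordering black faces. Averaged over the $k$ rootings, the number of slots at level $j$ relative to the root is $k^{-1}\sum_in_in_{i+j}$. This is an even function of $j$.

The levels with $n_i>0$ form an interval. If $\nu(1)$ were zero, all up-steps would therefore have level $0$. Every hypermap of positive weight would then satisfy $\dd(\rho,v)\leq1$ for all $\rho$ and $v$. Since $\sigma^2>0$, some of these hypermaps have at least five vertices, which contradicts planarity.
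\end{proof}

\subsection{Conditioning on the size}

Define the size $|S|$ of a slice as its number of up-steps if we count vertices, and as its number of nodes other than down-steps if we count edges. It differs from the size of the hypermap by a constant $\pm1$. This shift does not affect our statements, so from now on $n$ denotes the size of the slice. We set $\QQ_n:=\PP(\,\cdot\mid|S|=n)$.

The size is a sum of contributions $\xi\geq0$ of the blocks. We put
\begin{equation}\label{eq:gamma}
\mu:=\EE[\xi],\qquad\beta^2:=\sum_jj^2\nu(j),\qquad\gamma:=\Big(\frac{4\beta^4}{\sigma^2\mu}\Big)^{1/4}.
\end{equation}
The function $\phi(g)=\EE[g^{|S|}]$ solves $\phi=\EE[g^\xi\phi^k]$, where $k$ is the number of slots. The right-hand side is analytic near $(g,\phi)=(1,1)$. The smooth implicit-function schema (see \cite[Theorem VII.3]{FS09}, and \cite{BBY06} for the periodic case) shows that $|S|$ lives on an arithmetic progression, of step $\lambda$ say, along which
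\begin{equation}\label{eq:local}
\PP(|S|=n)\sim\lambda\sqrt{\frac{\mu}{2\pi\sigma^2}}\;n^{-3/2}.
\end{equation}
Let $\Sigma_j$ be the total size of $j$ independent slices. Gnedenko's local limit theorem \cite[\S50]{GK54} gives, uniformly for $k\geq1$ in the appropriate class modulo $\lambda$,
\begin{equation}\label{eq:forest}
\PP(\Sigma_j=k)=\lambda j\sqrt{\frac{\mu}{2\pi\sigma^2k^3}}\,\exp\Big(-\frac{\mu j^2}{2\sigma^2k}\Big)+o(j^{-2})\leq\frac{C}{j^2}.
\end{equation}

Under $\PP$, the blocks listed in depth-first order are the first terms of an independent sequence. Consider a statistic of blocks which is bounded by their number of nodes. By Cram\'er's bound, except with a probability exponentially small in $n$, its sum over the first $k$ blocks is within $\eps\max(k,n)$ of its mean for every $k$. By \eqref{eq:local}, this remains true under $\QQ_n$. We call this the \emph{law of large numbers for blocks}.

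In particular, the number of blocks is $n/\mu+o(n)$, and $V/n$, $E/n$ and $G/n$ tend to positive constants, with exponentially small deviation probabilities. The same bounds give $\QQ_n(E>k)\leq Cn^{3/2}e^{-ck}$ for $k\geq Cn$. They also show that all blocks have $O(\log n)$ nodes, with probability tending to $1$.

\begin{lem}\label{lem:tv}
Forget the root edge. The total variation distance between the pointed hypermap under $\QQ_n$ and the hypermap $M_n$ pointed at a uniform vertex tends to $0$.
\end{lem}

\begin{proof}
The density of the second law with respect to the first is proportional to $nE/(VG)$. By the above estimates, this variable converges in $L^1$ to a positive constant.
\end{proof}

Go around the skeleton in contour order, in total time $1$. Let $H_n(s)$ and $\Lambda_n(s)$ be the generation and the level of the up-node visited at time $s$.

\begin{prop}\label{prop:snake}
Under $\QQ_n$, for the uniform topology,
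$$
\Big(\frac{\sigma\sqrt\mu}{2\sqrt n}H_n,\ \frac{\Lambda_n}{\gamma n^{1/4}}\Big)\longrightarrow(\be,Z)\quad\text{in distribution.}
$$
\end{prop}

\begin{proof}
We use the main theorem of \cite{ADGM25}, which extends \cite{Mar08}. It concerns a critical offspring law with variance $\sigma^2>0$, finite third moment, and support of greatest common divisor $1$. The displacements of siblings may be dependent, provided that $\nu$ is centered and that the largest displacement has tail $o(k^{-4})$. It states that, conditionally on the tree having $N$ vertices, the contour processes of generations and of levels, divided by $\sqrt N$ and $N^{1/4}$, converge to $(2\be/\sigma,\beta\sqrt{2/\sigma}\,Z)$.

To meet the arithmetic condition, replace each vertex of the skeleton by a chain of vertices at the same level, of independent geometric length with mean $2$. The added vertices have size $0$. This halves $\sigma^2$, $\beta^2$ and $\mu$, and leaves $\gamma$ unchanged. By Cram\'er's bound, it doubles generations up to a negligible error, and it changes contour times by $o(1)$, uniformly. We may thus assume that the condition holds.

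It remains to change the conditioning, which we do by a classical absolute continuity argument (see for instance \cite{Kor12}). Fix $\delta\in(0,1/4)$, and put $N=\lfloor n/\mu\rfloor$ and $k=\lfloor(1-\delta)N\rfloor$. Suppose that the first $k$ blocks have total size $n'$ and leave $W\geq1$ slots unfilled. The density of their law under $\QQ_n$ with respect to $\PP$ is $\PP(\Sigma_W=n-n')/\PP(|S|=n)$. The congruence needed in \eqref{eq:forest} is automatic, because every completion of these blocks has size $n$ modulo $\lambda$.

When $n'=(1-\delta)n+o(n)$ and $W/\sqrt n$ stays in a compact subset of $(0,\infty)$, this density is equivalent to
$$
W\delta^{-3/2}\exp\big(-W^2/(2\sigma^2\delta N)\big).
$$
If we condition instead on the skeleton having $N$ vertices, the same computation with $\xi=1$ gives the same equivalent. Under that conditioning, the requirements on $n'$ and $W$ hold with probability arbitrarily close to $1$. The two laws of the first $k$ blocks are therefore at total variation distance $o(1)$.

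This proves the convergence on $[0,1-2\delta]$. The same argument applies to the mirror image of the skeleton, and gives tightness on $[2\delta,1]$.
\end{proof}

Since generations are $o(n)$, the law of large numbers for blocks has a further consequence. Uniformly in $s$, the blocks met before time $s$ carry a proportion $s+o(1)$ of the size and of the up-steps.

\subsection{A word on stopping lines}

Fix a property of finite sequences of integers. The associated \emph{stopping line} $\cL$ is the set of up-nodes whose sequence of ancestral levels has this property, while no shorter prefix has it. The \emph{cap} is the slice in which each sub-slice rooted on $\cL$ is contracted to a marked up-step. Under $\PP$ and given the cap, these sub-slices are independent copies of $S$.

Let $X$ be a random walk with step distribution $\nu$, started from $0$. By summing over generations, we see that $\EE|\cL|$ is the probability that $X$ has the property at some time. In particular, $\EE|\cL|\leq1$.

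For $h\geq0$, let $\cL_h$ be the line of first visits to the level $-h$. We say that its cap is \emph{$\Delta$-clean} if its walk stays at or above $-h-\Delta$. Let $\cL_{h,\Delta}$ be the line of first visits to $(-\infty,-h-\Delta]$ which are not preceded by a visit to $-h$.

Finally, let $q(r)$ be the probability that $S$ has depth at least $r$. A slice is called \emph{$r$-standard} if it has depth at least $r$, at least $r^4$ up-steps, and all its labels in $[-Ar,Ar]$, where $A$ is the constant of the next lemma.

\begin{lem}\label{lem:lines}
There exists $A$ such that, for all large $r$ and $\Delta$ and all $h\geq0$:
\begin{enumerate}
\item $cr^{-2}\leq\PP(S\text{ is $r$-standard})\leq q(r)\leq Cr^{-2}$;
\item $\EE|\cL_{h,\Delta}|\leq C/\Delta$;
\item the cap of $\cL_h$ is $\Delta$-clean with probability at least $1-C\Delta^{-3}$.
\end{enumerate}
\end{lem}

\begin{proof}
The ladder heights of $X$ have an exponential moment. Hence the overshoot of $X$ at its first passage below a given level has exponential tails, uniformly in that level.

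1. By Proposition \ref{prop:snake}, we can choose $B$ and then $A$ such that, for $Br^4\leq n\leq2Br^4$, the slice is $r$-standard with $\QQ_n$-probability at least $1/2$. Summing \eqref{eq:local} over these sizes gives the lower bound.

For the upper bound, fix $\theta=1/(32\beta^2)$. By Kolmogorov's estimate, the skeleton has more than $\theta r^2$ generations with probability at most $Cr^{-2}$. Suppose that it has fewer, and that the depth is at least $4r$. Then some first passage at or below $-r$ either lands below $-3r$, or carries a sub-slice of depth at least $r$. By the maximal inequality, $X$ reaches $(-\infty,-r]$ within $\theta r^2$ steps with probability at most $1/32$. Thus
$$
q(4r)\leq Cr^{-2}+Ce^{-cr}+q(r)/32,
$$
which shows that $r^2q(r)$ is bounded.

2. By Lemma \ref{lem:nu}, the walk $X$ is irreducible and centered. Its potential kernel $\mathfrak a$ is nonnegative, vanishes at $0$, is harmonic elsewhere, and satisfies $\mathfrak a(j)\sim|j|/\beta^2$ \cite[\S\S28--29]{Spi76}. By optional stopping, the walk started from $-h-j$ reaches $(-\infty,-h-\Delta]$ before $-h$ with probability at most $Cj/\Delta$. We conclude by taking for $j$ the overshoot at the first passage at or below $-h$.

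3. If the cap is not $\Delta$-clean, it contains an up-step of level less than $-h-\Delta$, with no ancestor of level $-h$. This step descends from a node of $\cL_{h,\Delta/2}$. That node either has level less than $-h-3\Delta/4$, or carries a sub-slice of depth at least $\Delta/4$. The probability is therefore at most $Ce^{-c\Delta}+C\Delta^{-1}q(\Delta/4)$.
\end{proof}

\section{A law of large numbers for rows of slices}\label{sec:rows}

We now fix a local distance, so the black faces of our slices carry their arrays of costs. We first define the cost of going down through a row of independent slices. We then compare this cost at two different scales, and deduce that it grows linearly.

\subsection{A few notations}

A \emph{diagram} is a walk with steps $\pm1$, indexed by an interval or by a circle, together with black faces whose corners are located at positions. A \emph{path} in a diagram is a sequence of moves of three kinds:
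\begin{itemize}
\item a \emph{face move} between two corners of a black face, at the cost given by its array;
\item a \emph{step} between two neighboring positions, at cost $K$;
\item a \emph{jump} between two positions of the same label, over an interval on which the walk does not go below this label, at cost $0$.
\end{itemize}
In a linear diagram, the least cost from $i$ to $j$ using only steps and jumps is $K$ times the distance in the tree coded by the walk, namely
\begin{equation}\label{eq:tree}
K\Big(L_i+L_j-2\min_{[i,j]}L\Big).
\end{equation}
In the circular diagram of a closed slice, the least cost of a path is exactly $d_\omega$. Indeed, jumps join the positions of a same vertex, and a step is never cheaper than the face move along the same edge. We can also \emph{unroll} this diagram into a periodic linear one. Paths lift and project without change of cost.

Let $(S_j)$ be a sequence of slices and $\Delta\geq1$ an integer. The \emph{row} with parameter $\Delta$ is obtained by concatenating the $S_j$, with $\Delta+1$ down-steps followed by $\Delta$ up-steps between two consecutive ones. Each $S_j$ thus starts at a position $o_j$ of label $0$, and a jump between distinct slices is only possible at a label at most $-\Delta$. A finite row is completed on its right by an infinite sequence of down-steps. For $r>\Delta$, the \emph{descent cost} from $o_j$ is the least cost of a path from $o_j$ to a label at most $-r$.

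\begin{lem}\label{lem:moves}
Consider a linear diagram containing a sequence $(S_j)$ of disjoint sub-slices, in this order, all rooted at level $-h$.
\begin{enumerate}
\item A path which starts outside the interiors of the $S_j$, and which is stopped at its first label at most $-h+1$, does not enter these interiors. Such paths and their costs can be read on the diagram in which the $S_j$ are contracted.
\item Assume that the walk stays at or above $-h-\Delta$ between consecutive $S_j$. Then the least cost between two positions of the $S_j$ is no larger in the diagram than in their row with parameter $\Delta$.
\item Assume moreover that the walk reaches $-h-r$ to the right of each $S_j$. Then one can go from $o_j$ to a label at most $-h-r$ in the diagram, at a cost no larger than the descent cost in the row.
\end{enumerate}
\end{lem}

\begin{proof}
1. The two ends of $S_j$ have labels $-h$ and $-h+1$. A step or a face move can only enter $S_j$ from one of them. A jump passing over one of them takes place at a label at most $-h+1$.

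2. Keep the face moves of a path in the row. Between two of them, the path pays at least \eqref{eq:tree}, and this quantity is no larger in the diagram.

3. Take an optimal descent in the row, stopped at its first label at most $-r$. Let $p$ be the endpoint of its last face move, or $p=o_j$ if there is none. By the second point, we can reach $p$ in the diagram at no greater cost. After $p$, the path in the row pays at least $K(L_p+r)^+$, where $L_p$ is the label in the row. In the diagram, this is the price of going from $p$ to the first position at or after $p$ with label at most $-h-r$.
\end{proof}

Set $\Delta(r):=\lfloor r^{9/10}\rfloor$ and $N(r):=\lfloor r^{21/10}\rfloor$. Consider the row with parameter $\Delta(r)$ made of independent copies $(S_j)_{|j|\leq N(r)}$ of $S$. Let $T_r$ be its descent cost from $o_0$ to the label $-r$. By \eqref{eq:tree}, we have $0\leq T_r\leq Kr$. Here is the main statement of this section.

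\begin{prop}\label{prop:lln}
There exists $c_\omega\in[0,K]$ such that $T_r/r\to c_\omega$ in probability.
\end{prop}

\subsection{Relation between two scales}

\begin{lem}\label{lem:scales}
Let $\kappa=1/1000$. Let $r$ be large, let $r^{1+\kappa}\leq R\leq r^{1+3\kappa}$, and put $k=\lceil R/r\rceil$. One can couple $T_R$ with independent copies $T^{(0)},\dots,T^{(k-1)}$ of $T_r$ so that, with probability at least $1-Cr^{-\kappa/2}$,
$$
T_R\leq T^{(0)}+\dots+T^{(k-1)}+CRr^{-1/10}.
$$
\end{lem}

\begin{proof}
We work in the row defining $T_R$, and we put $h_i:=\Delta(R)+2+i(r+1)$ for $0\leq i\leq k$. Let $\cN_0$ be the line of first visits to the level $-h_0$ in its slices. Let $\cN_{i+1}$ be the line of first visits to $-h_{i+1}$ in the sub-slices rooted on $\cN_i$. The $i$-th cap is the row in which the sub-slices rooted on $\cN_i$ are contracted. The caps generate an increasing sequence of $\sigma$-fields $\cF_i$.

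Call the $i$-th cap clean if its walk, apart from the final infinite descent, stays at or above $-h_i-\Delta(r)$. Since $\EE|\cN_i|\leq2N(R)+1$, Lemma \ref{lem:lines} shows that all the caps are clean, except with probability at most
\begin{equation}\label{eq:clean}
CkN(R)\Delta(r)^{-3}\leq Cr^{-1/2}.
\end{equation}

\paragraph{Construction of a path.} We build positions $p_0,\dots,p_k$ such that $p_i$ belongs to the $i$-th cap, is $\cF_i$-measurable, and has label at most $-h_i+1$. Let $p_0$ be the first position to the right of $o_0$ with label $-h_0+1$. It is reached at cost $K(h_0-1)$.

Given $p_i$, let the \emph{window} $J_i$ consist of the $N(r)$ nodes of $\cN_i$ preceding $p_i$ and of the $N(r)+1$ nodes following it. If there are too few nodes on one side, we take all of them and call the window incomplete. We declare a failure if the window is incomplete or if the cap is not clean.

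Otherwise, the sub-slices rooted on $J_i$ form a copy of the row defining $T_r$, independent of $\cF_i$. Let $T^{(i)}$ be its descent cost. By \eqref{eq:tree}, its origin is reached from $p_i$ at cost at most $K(2\Delta(r)+1)$. The construction in the third point of Lemma \ref{lem:moves} then leads, at cost at most $T^{(i)}$, to a position $p_{i+1}$ of label at most $-h_i-r=-h_{i+1}+1$.

By the first point of that lemma, the optimal descent can be selected by looking only at the next cap. Hence $T^{(i)}$ and $p_{i+1}$ are $\cF_{i+1}$-measurable, and $p_{i+1}$ belongs to that cap. After a failure, we take fresh copies of $T_r$ for the remaining variables. The $T^{(i)}$ are thus independent.

If there is no failure, then $p_k$ has label at most $-R$. The cost of the path exceeds $\sum_iT^{(i)}$ by at most $Kh_0+kK(2\Delta(r)+1)\leq CRr^{-1/10}$.

\paragraph{The windows are complete.} Let $W:=k^{3/4}r^{21/20}$, so that $W>2(h_k+\Delta(r))$ for large $r$. We use the first point of Lemma \ref{lem:lines} twice. On each side of $o_0$, some slice of the row has depth at least $W$, except with probability at most
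$$
2\exp(-cN(R)/W^2)\leq2\exp(-ck^{3/5}).
$$
Moreover, no sub-slice rooted on a window, complete or not, has depth at least $W/2$, except with probability at most
$$
k(2N(r)+1)\,q(W/2)\leq Ck^{-1/2}\leq Cr^{-\kappa/2}.
$$

Assume that these two events hold and that all the caps are clean. We show by induction that the walk stays above $-W$ between $o_0$ and $p_i$. This is clear for $i=0$. If it holds for $i$, then the two slices of depth at least $W$ reach the label $-W$ on opposite sides of $p_i$. As the cap is clean, they do so inside sub-slices rooted on $\cN_i$. These sub-slices are too deep to be rooted on $J_i$, so $J_i$ is complete. The walk stays above $-W$ on the interval spanned by $J_i$, and also along the final descent to $p_{i+1}$. This ends the induction and rules out a failure.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:lln}}

Put $\tau(r):=\EE[T_r]/r\in[0,K]$. Taking expectations in Lemma \ref{lem:scales} gives
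$$
\tau(R)\leq\tau(r)+Cr^{-\kappa/2}\qquad\text{for }r^{1+\kappa}\leq R\leq r^{1+3\kappa}.
$$
Fix a large $r_0$ and define $r_{j+1}:=\lceil r_j^{1+\kappa}\rceil$. The intervals $[r_j^{1+\kappa},r_j^{1+3\kappa}]$ cover a half-line. Therefore
$$
\limsup_{R\to\infty}\tau(R)\leq\tau(r_0)+C\sum_{j\geq0}r_j^{-\kappa/2}.
$$
The sum tends to $0$ as $r_0\to\infty$, so $\tau$ has a limit $c_\omega$.

Now apply Lemma \ref{lem:scales} with $r=\lfloor R^{1/(1+2\kappa)}\rfloor$. By Chebyshev's inequality, $\PP(T_R>(c_\omega+\eps)R)\to0$ for every $\eps>0$. Since $T_R/R$ is bounded and its mean tends to $c_\omega$, it converges to $c_\omega$ in probability. \qed

\section{Comparing distances on a large hypermap}\label{sec:finite}

In this section we transfer Proposition \ref{prop:lln} to $M_n$. There are two obstacles. The slices below a given level are arranged in a circle, around which a path could wind, and the conditioning makes them dependent. The next two subsections deal with these obstacles in turn.

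\subsection{A rough comparison via hypermaps with a boundary}

Let $F_P^\bullet$ be the total weight of hypermaps with a rooted black boundary face of degree $P$, this face carrying no weight. The formula $\partial_tF_P^\bullet=[z^0]y(z)^P$ is proved in \cite{AB25}. It is the monochromatic case of the formula for accessibly pointed hypermaps used in \cite{BEL26,Lej26}. As the total weight of slices is $u_c$, it gives
\begin{equation}\label{eq:disk}
F^\bullet_P\leq t\,y(z)^P\qquad\text{for all }z>0,
\end{equation}
where $y$ is evaluated at $(u_c,1)$.

\begin{lem}\label{lem:rough}
There exists $K_0$ such that, with probability tending to $1$, all vertices $v,v'$ of $M_n$ satisfy $\dd(v,v')\leq K_0(d_\bullet(v,v')+\log n)$.
\end{lem}

\begin{proof}
If $d_\bullet(v,v')=k\geq1$, then $v$ and $v'$ are joined by a chain of $k$ distinct black faces, in which consecutive faces meet at $k-1$ distinct vertices. Following their contours shows that $\dd(v,v')$ is at most the sum $P$ of their degrees $d_1,\dots,d_k$. This settles the case of bounded black degrees.

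In the other case, split each of the $k-1$ vertices between a corner of each of the two faces meeting there. This merges the chain into a single black face of degree $P$, and adds $k-1$ vertices. Root this face at a corner of the first face of the chain. To undo the operation, it suffices to know the degrees and, in each face, the offset between the corners where the chain enters and leaves it. Given the degrees, there are at most $\prod_id_i$ possibilities.

We may assume that $E\leq Cn$, so that there are at most $Cn$ choices for the original root edge. By Proposition \ref{prop:bij} and \eqref{eq:local}, the total weight of the possible values of $M_n$ is at least $cn^{-5/2}$. By \eqref{eq:disk}, the probability of seeing a chain with the given degrees is thus at most
$$
Cn^{7/2}\prod_{i=1}^kt^{-1}d_i\,t^\bullet_{d_i}\,y(z)^{d_i}.
$$
By (R3), we can choose $z$ and $\eps>0$ such that $B:=t^{-1}\sum_dd\,t_d^\bullet\,y(z)^de^{\eps d}$ is finite. A chain with $P>K_0(k+\log n)$ then exists with probability at most $Cn^{7/2-\eps K_0}\sum_k(Be^{-\eps K_0})^k$. This tends to $0$ if $K_0$ is large enough.
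\end{proof}

By Lemma \ref{lem:tv}, this comparison also holds under $\QQ_n$. It yields the volume estimate which will prevent winding.

\begin{lem}\label{lem:balls}
Fix $C_0,c_0>0$. Let $\mathcal B_\eps$ be the event that, for some vertex $v$, at least $c_0\eps^2n$ vertices $v'$ satisfy $d_\omega(v,v')\leq C_0\eps n^{1/4}$. Then $\limsup_n\QQ_n(\mathcal B_\eps)=O(\eps)$ as $\eps\to0$.
\end{lem}

\begin{proof}
Let $I(\eps)$ be the Lebesgue measure of $\{s:Z_s-\min Z\leq\eps\}$. Le Gall \cite[Section 6]{LG10} proved that $\EE[I(\eps)^p]\leq C_{p,\delta}\,\eps^{4p-\delta}$ for all integers $p\geq1$ and all $\delta\in(0,1]$. We use $\EE[I(\eps)^2]\leq C\eps^7$.

By Lemma \ref{lem:tv}, we may treat $\rho$ as a uniform vertex. On $\mathcal B_\eps$, it falls in the ball under consideration with conditional probability at least $c\eps^2$. In that case, \eqref{eq:trivial} and Lemma \ref{lem:rough} show that at least $c_0\eps^2n$ vertices lie within directed distance $C\eps n^{1/4}$ from $\rho$. Propositions \ref{prop:bij} and \ref{prop:snake} then give
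$$
c\eps^2\limsup_n\QQ_n(\mathcal B_\eps)\leq\PP\big(I(C\eps)\geq c\eps^2\big)\leq C\eps^3.\qedhere
$$
\end{proof}

\subsection{Removing the conditioning}

\begin{lem}\label{lem:decond}
Let $\cL$ be a stopping line.
\begin{enumerate}
\item If the event $\cA$ depends only on the cap and $\theta>0$, then
$$
\QQ_n\big(\cA,\text{ some sub-slice rooted on $\cL$ has size at least }\theta n\big)\leq C\theta^{-3/2}\,\EE\big[|\cL|\,\mathbf 1_{\cA}\big].
$$
\item On $\{|\cL|\geq m\}$, select $m$ nodes of $\cL$ as a function of the cap. If the event $\cA\subseteq\{|\cL|\geq m\}$ does not depend on their sub-slices, then $\QQ_n(\cA)\leq Cn^{3/2}m^{-2}\,\PP(\cA)$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first point, sum over the choice of the large sub-slice, and condition on everything else. Its size must then take one prescribed value, at least $\theta n$, which has probability at most $C(\theta n)^{-3/2}$. For the second point, the total size of the $m$ selected sub-slices must take one prescribed value, and we use \eqref{eq:forest}. In both cases we divide by $\PP(|S|=n)\geq cn^{-3/2}$.
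\end{proof}

From now on, $D$ denotes the depth of the slice under $\QQ_n$.

\begin{lem}\label{lem:length}
For every $\eta>0$, there exists $\alpha>0$ such that, for large $n$ and all $h\geq\eta n^{1/4}$,
$$
\QQ_n\big(D\geq h+\eta n^{1/4},\ |\cL_h|\notin[4\alpha\sqrt n,\sqrt n/\alpha]\big)\leq\eta.
$$
\end{lem}

\begin{proof}
By Proposition \ref{prop:snake} and the observation following it, there exists $\theta>0$ with the following property. With probability at least $1-\eta/2$, every sub-slice of depth at least $\eta n^{1/4}/3$ has size at least $\theta n$, and all blocks have $O(\log n)$ nodes.

Work on this event, assume that $D\geq h+\eta n^{1/4}$, and let $\Delta=\eta n^{1/4}/2$. An up-step of minimal level descends from a node of $\cL_{h,\Delta}$ or of $\cL_h$. The sub-slice of this node has depth at least $\eta n^{1/4}/3$, hence size at least $\theta n$.

We now apply Lemmas \ref{lem:lines} and \ref{lem:decond}. The case of $\cL_{h,\Delta}$ has probability at most $C\theta^{-3/2}/\Delta$, which tends to $0$. The case of $\cL_h$ together with $|\cL_h|<4\alpha\sqrt n$ has probability at most
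$$
C\theta^{-3/2}\alpha\sqrt n\,q(h)\leq C\theta^{-3/2}\eta^{-2}\alpha.
$$
Finally, $\PP(|\cL_h|\geq m)\leq1/m$, so the second point of Lemma \ref{lem:decond} gives $\QQ_n(|\cL_h|>\sqrt n/\alpha)\leq C\alpha^3$. It suffices to take $\alpha$ small.
\end{proof}

\subsection{The cost of crossing a band}

For $1\leq h\leq D+1$, let $\Phi(h)$ be the least cost of a path from the position $0$ to a label at most $-h+1$, in the closed slice. Then $\Phi(1)=0$ and $\Phi(D+1)=d_\omega(0,\rho)$, and the increments of $\Phi$ lie in $[0,K]$.

\begin{prop}\label{prop:band}
For every $\eta>0$, there exists $\eps\in(0,\eta/2)$ with the following property. Put $r=\lfloor\eps n^{1/4}\rfloor$. For large $n$ and all $h\geq\eta n^{1/4}$,
$$
\QQ_n\big(D\geq h+\eta n^{1/4},\ |\Phi(h+r+1)-\Phi(h)-c_\omega r|>\eta r\big)\leq2\eta.
$$
\end{prop}

\begin{proof}
Take $\alpha$ from Lemma \ref{lem:length}. In this proof, the constants may depend on $\eta$ and $\alpha$, but not on $\eps$, $n$ or $h$. Put $\ell=|\cL_h|$, $m=\lfloor\alpha\sqrt n\rfloor$ and $\Delta=\Delta(r)$. At the price of a probability $\eta$, we work on the event $\cG:=\{4m\leq\ell\leq\sqrt n/\alpha\}$.

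Let $\cA$ be an event which depends on at most $3m$ of the sub-slices, selected from the cap. Suppose that its conditional probability under $\PP$, given the cap, is at most $\pi$. As $\PP(\cG)\leq1/(4m)$, Lemma \ref{lem:decond} gives
\begin{equation}\label{eq:transfer}
\QQ_n(\cA\cap\cG)\leq Cn^{3/2}m^{-3}\pi\leq C\pi.
\end{equation}
By the same lemma and Lemma \ref{lem:lines}, the probability that $\cG$ holds while the cap is not $\Delta$-clean is at most $Cn^{1/2}\Delta^{-3}$. This tends to $0$, because $\Delta^3$ has order $n^{27/40}$.

We therefore assume that the cap is $\Delta$-clean and that $D\geq h+\eta n^{1/4}$. Unroll the closed slice, and let $(S_j)_{j\in\mathbb Z}$ be the $\ell$-periodic sequence of the sub-slices rooted on $\cL_h$. Let $\Theta_j$ be the descent cost from $o_j$ in their row with parameter $\Delta$. Some $S_j$ has depth at least $r$, so $\Theta_j\leq Kr$ for all $j$.

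\paragraph{From the hypermap to the row.} We claim that
\begin{equation}\label{eq:sandwich}
\min_j\Theta_j-K(2\Delta+1)\leq\Phi(h+r+1)-\Phi(h)\leq\max_j\Theta_j+K(2\Delta+1).
\end{equation}
By Lemma \ref{lem:moves}, an optimal path for $\Phi(h)$ can be taken to end in the cap. From there we reach the next $o_j$ at cost at most $K(2\Delta+1)$, and the third point of that lemma gives the upper bound.

For the lower bound, call a position \emph{exposed} in either of two cases:
\begin{itemize}
\item it lies in the interior of no $S_j$;
\item it lies in the interior of some $S_j$, its label is at least $-h-\Delta$, and the walk does not go below this label between it and one of the two ends of $S_j$.
\end{itemize}
All exposed positions have labels at least $-h-\Delta$. An optimal path for $\Phi(h+r+1)$ thus starts at an exposed position and ends at one which is not. Let $p$ be its last exposed position.

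Each move after $p$ ends at a position which is not exposed. It therefore either takes place inside a single $S_j$, or is a jump at a label less than $-h-\Delta$. All these moves are allowed in the row. The first of them shows that $p$ belongs to some $S_j$. Being exposed, $p$ realizes the minimum of the walk between itself and an end of $S_j$.

Consequently, the label of $p$ is at most $-h+1$, and the path has paid at least $\Phi(h)$ to reach it. Moreover, in the row, $p$ is reached from $o_j$ or from $o_{j+1}$ at cost at most $K(2\Delta+1)$. This proves \eqref{eq:sandwich}.

\paragraph{Reduction to finitely many starting points.} Let $g=\lceil\eps^3r^2\rceil$, which is less than $m$ if $\eps$ is small. Call \emph{grid indices} the multiples of $g$ in $[0,\ell)$ and their translates by multiples of $\ell$. There are at most $C\eps^{-5}$ of them in a period.

Call a slice \emph{large} if its depth is at least $\eta r/(8K)$. By \eqref{eq:transfer}, the probability that two large slices occur between some pair of consecutive grid indices is at most
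$$
C\eps^{-5}\big(g\,q(\eta r/(8K))\big)^2\leq C\eps.
$$
Outside this event, each $o_j$ is separated by no large slice from some $o_{j'}$ with $j'$ a grid index. Then \eqref{eq:tree} gives $|\Theta_j-\Theta_{j'}|\leq\eta r/4$. It remains to prove that $|\Theta_j-c_\omega r|\leq\eta r/4$ at every grid index.

\paragraph{Ruling out winding.} Fix a grid index $j$, and consider the finite row $S_{j-m},\dots,S_{j+m}$. Say that it is \emph{confined} if, on each side of $o_j$, it contains a slice of depth at least $r$ which cannot be reached from $o_j$ at cost at most $Kr$ within this row.

A path cannot jump over a slice of depth at least $r$ before reaching the label $-r$. So in any row extending a confined row, a stopped descent of cost at most $Kr$ stays between these two slices. The descent cost is therefore the same in all such extensions. This applies to the periodic row. It also applies to the row defining $T_r$, since $N(r)\geq m$ for large $n$.

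By \eqref{eq:transfer}, the probability that some grid index is confined and has $|\Theta_j-c_\omega r|>\eta r/4$ is thus at most
$$
C\eps^{-5}\,\PP(|T_r-c_\omega r|>\eta r/4).
$$
This tends to $0$ as $n\to\infty$, by Proposition \ref{prop:lln}.

Finally, we show that all grid indices are confined. By Lemma \ref{lem:lines}, Chernoff's bound and \eqref{eq:transfer}, each of the finite rows contains at least $c\eps^{-2}$ slices which are $r$-standard on each side of its origin, except with probability at most $C\eps^{-5}\exp(-c\eps^{-2})$.

Suppose that such a row is not confined. On one side, all the standard slices can then be reached at cost at most $Kr$. By \eqref{eq:tree}, all their positions can be reached at cost at most $(1+4A)Kr$. The same holds in the hypermap, by Lemma \ref{lem:moves}. The up-steps of these slices provide at least $c\eps^{-2}r^4\geq c\eps^2n$ distinct vertices. By Lemma \ref{lem:balls}, this has probability at most $C\eps+o(1)$.

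Altogether, the probability in the statement is at most $\eta+C\eps+C\eps^{-5}\exp(-c\eps^{-2})+o(1)$, uniformly in $h$. We conclude by taking $\eps$ small.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:dist}}

Apply Proposition \ref{prop:band} at the levels $h=1+i(r+1)$, and add up the increments of $\Phi$. The levels within $\eta n^{1/4}$ of $0$ or of $D$ contribute an error at most $C\eta n^{1/4}$. Every other band contributes a mean error at most $C\eta r$. Hence, for every $B>0$ and for large $n$,
$$
\EE_{\QQ_n}\Big[|d_\omega(0,\rho)-c_\omega D|\,\mathbf 1_{D\leq Bn^{1/4}}\Big]\leq C(1+B)\,\eta\,n^{1/4},
$$
where $C$ does not depend on $\eta$. The variables $D/n^{1/4}$ are tight, and $D=\dd(\rho,0)$. So $d_\omega(0,\rho)-c_\omega\dd(\rho,0)=o(n^{1/4})$ in probability. The same holds with the head of the root edge in place of its tail $0$.

Fix $\eta>0$, and call a pair $(v,v')$ \emph{bad} if $|d_\omega(v',v)-c_\omega\dd(v,v')|>\eta n^{1/4}$. Under $\QQ_n$, the root is uniform among the $O(n)$ geodesic edges, and every vertex other than $\rho$ is the head of one of them. The proportion of vertices $v'$ such that $(\rho,v')$ is bad therefore tends to $0$ in probability. By Lemma \ref{lem:tv}, so does the proportion of bad pairs in $M_n$.

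The graph distance is at most the distance in the spanning tree. By Proposition \ref{prop:snake}, there is thus $\theta>0$ such that, with probability at least $1-\eta$, every $\dgr$-ball of radius $\eta n^{1/4}$ contains at least $\theta V$ vertices. When the proportion of bad pairs is less than $\theta^2$, every pair is then within distance $\eta n^{1/4}$ of a pair which is not bad. By \eqref{eq:trivial} and Lemma \ref{lem:rough}, passing from one pair to the other changes $d_\omega$ and $\dd$ by at most $C\eta n^{1/4}$. We obtain
\begin{equation}\label{eq:reversed}
\max_{v,v'}\big|d_\omega(v',v)-c_\omega\dd(v,v')\big|=o(n^{1/4})\quad\text{in probability.}
\end{equation}

The maximum of $\dd$ has order $n^{1/4}$, so \eqref{eq:trivial} and Lemma \ref{lem:rough} force $c_\omega\geq1/K_0>0$. Applying \eqref{eq:reversed} to the symmetric distance $\dgr$ now shows that $\dd(v,v')-\dd(v',v)=o(n^{1/4})$ uniformly. We may thus exchange the two arguments of $\dd$ in \eqref{eq:reversed}, which completes the proof. \qed

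\section{From distances to the Brownian sphere}\label{sec:sphere}

\subsection{Proof of Theorem \ref{th:sphere}}

Theorem \ref{th:dist} makes the rerooting argument of \cite{LG13} available, as in \cite{Car21}. We work under $\QQ_n$, which is enough by Lemma \ref{lem:tv}.

For $s\in[0,1]$, let $v_n(s)$ be the head of the up-step of rank $\max(1,\lceil s(V-1)\rceil)$. This step is visited at contour time $s+o(1)$. Hence the label $Z_n(s)$ of $v_n(s)$, divided by $\gamma n^{1/4}$, converges to $Z$ jointly with Proposition \ref{prop:snake}. Put
$$
D_n(s,s'):=\frac{\dgr(v_n(s),v_n(s'))}{c_{\mathrm{gr}}\gamma n^{1/4}}.
$$

Consider a position of minimal label on either arc between $v_n(s)$ and $v_n(s')$. It is joined to these two vertices by directed paths of the spanning tree, whose lengths are the differences of labels. Theorem \ref{th:dist} therefore gives $D_n\leq D_n^\circ+o(1)$ uniformly, where $D_n^\circ$ is defined like $D^\circ$ from the rescaled labels.

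With the triangle inequality, this shows that $(D_n)$ is tight and that its limits are continuous. Along a subsequence, we may assume that all our processes converge almost surely. The limit $D_\infty$ of $D_n$ is a pseudo-distance with $D_\infty\leq D^\circ$.

Suppose that $s<s'$ and $\be_s=\be_{s'}$, with $\be>\be_s$ on $(s,s')$. There are up-nodes $e_n$ whose first and last visits occur at times tending to $s$ and $s'$. The first and last up-steps of the sub-slice of $e_n$ have ranks $(s+o(1))V$ and $(s'+o(1))V$, and their levels are within $o(n^{1/4})$ of that of $e_n$. The walk only goes down from $e_n^-$ to the first of them, and from the last of them to $e_n^+$. Since $e_n^-$ and $e_n^+$ are joined by an edge, we get $D_\infty(s,s')=0$.

The local minima of $\be$ are distinct, so the triangle inequality extends this to all pairs with $\be_s=\be_{s'}=\min_{[s,s']}\be$. It follows that $D_\infty\leq D^*$.

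Let $U,U'$ be independent uniform variables in $[0,1]$. By Lemma \ref{lem:tv}, the distance between two uniform vertices has the same limit law as the distance between $\rho$ and a uniform vertex. By Theorem \ref{th:dist} and Proposition \ref{prop:bij}, the variable $D_\infty(U,U')$ is thus distributed as $Z_U-\min Z$. The rerooting invariance of the Brownian sphere \cite[Corollary 7.3]{LG13} states that $D^*(U,U')$ has this law too. Hence $D_\infty=D^*$ almost everywhere, and then everywhere by continuity.

The coding by $[0,1]$ now provides a correspondence of vanishing distortion between the Brownian sphere and the vertices other than $\rho$. It also provides a coupling of their measures which is supported on this correspondence. Adding back $\rho$ does not change the limit. \qed

\subsection{Proof of Corollary \ref{cor:examples}}

In each case we find regular critical weights which give the required law.

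\paragraph{Bounded degrees.} Multiply $t$ by a parameter $g$ if we count vertices, and multiply all the weights by $g$ if we count edges. By Euler's relation, the law of $M_n$ is unchanged.

Call \emph{type} of a node its color together with its increment. Keep only the finitely many types which occur in slices of positive weight. The generating series of the trees of these types solve a polynomial system with nonnegative coefficients, namely \eqref{eq:system} together with $u=t+\psi$. They converge for small $g$. This is clear if we count edges. If we count vertices, there are $O(V)$ faces of degree at least $3$, and chains of digons contribute geometric series in $t_2^\circ t_2^\bullet$.

In the dependency graph of the system, every type can be reached from that of up-nodes. We claim that the latter can be reached from every cycle. Otherwise, the trees rooted at the types of some cycle contain no up-step, so all their increments are nonpositive. Their white faces then have increment $0$, as do all the descendants of these faces. The cycle thus consists of the two types of increment $0$, and $a_0,b_0>0$.

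Using children of increment $0$ to fill faces of degrees $p$ and $q$, we get $a_1,b_1>0$. If $q\geq3$, a white face of increment $0$ can have children of increments $1,-1,0,\dots,0$. If $p\geq3$, the same is true of a black face. In both cases an up-step appears, which proves the claim. The types which do not lead to up-nodes therefore have polynomial series. After substituting them, we are left with an irreducible system.

This system is nonlinear. Indeed, draw $pq$ parallel segments, merge their left ends by consecutive groups of $p$, and merge their right ends by consecutive groups of $q$. The dual of a connected component is a hypermap of positive weight. It has no face of degree $1$ and some face of degree at least $3$, so one of its blocks has at least two slots.

By the Drmota--Lalley--Woods argument \cite[Section VII.6]{FS09}, the series are finite at their common radius of convergence $g_c$, and the Jacobian matrix $J$ has spectral radius $1$ there. Take $g=g_c$, and let $u_c$ be the value of $u$. Let $J'$ be obtained from $J$ by deleting the row and the column of up-nodes. By the Perron--Frobenius theorem, its spectral radius is less than $1$.

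The implicit function theorem then provides a positive solution of \eqref{eq:system}, restricted to our types, slightly beyond $(u_c,1)$. This solution bounds the power series, whence (R2). Finally, $0=\det(I-J)=\det(I-J')\,(1-\partial_u\psi)$ gives (R1), and (R3) is automatic.

\paragraph{Constellations.} Take $t=1$, $t_m^\bullet=g$ and $t^\circ_{mk}=1$ for all $k\geq1$. By induction from the leaves, black increments are congruent to $1$ and white increments to $-1$ modulo $m$. Hence $x(z)=uz+\zeta gz^{1-m}$ and
$$
\psi(u,\zeta)=(m-1)\zeta g\,b_{m-1}=\zeta\sum_{k\geq1}\binom{mk-1}{k}(\zeta gu^{m-1})^k.
$$
With $Y=gu_c^{m-1}$, condition (R1) reads
$$
u_c=1+\sum_{k\geq1}\binom{mk-1}{k}Y^k,\qquad\sum_{k\geq1}\big((m-1)k-1\big)\binom{mk-1}{k}Y^k=1.
$$
By Stirling's formula, the last series diverges at its radius of convergence. The second equation thus has a solution $Y$ strictly inside this radius, which determines $u_c$ and $g$. Condition (R2) follows, and (R3) is automatic.

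\paragraph{Uniform hypermaps.} Take $t=t_d^\circ=t_d^\bullet=1/8$ for all $d$, so that $w=8^{-E-2}$. Let $P$ and $Q$ be the power series in $(u,\zeta)$ defined by
\begin{equation}\label{eq:PQ}
Q=\frac\zeta8+PQ+Q^2,\qquad P=\frac{u}{(1-Q)^2}.
\end{equation}
This is a version of the parametrization of Arqu\`es \cite{Arq86}. With $z_0=1/(1-Q)$, we have
$$
x(z)=uz+\frac{Q(1-P)}{1-z_0/z},\qquad y(z)=\frac1z+\frac{Q(1-P)}{1-uz_0z},\qquad\psi=PQ^2.
$$
To check this for small $(u,\zeta)$, note that $y(z_0)=1$ and $-z_0y'(z_0)=(1-P-Q)/(1-P)$. The rational function $(\zeta/8)/(1-y(z))$ is therefore the sum of $Q(1-P)/(1-z_0/z)$ and of a function whose only pole is far from the origin, with Taylor expansion $PQ^2z+\cdots$. This gives the equations for the $a_i$ and the value of $\psi$. The equations for the $b_i$ follow from the symmetry $y(z)=x(1/(uz))$.

At $(u,\zeta)=(9/64,1)$, the system \eqref{eq:PQ} has the solution $P=Q=1/4$. Its Jacobian matrix there is $\left(\begin{smallmatrix}3/4&1/4\\2/3&0\end{smallmatrix}\right)$, whose spectral radius is less than $1$. By convexity, this solution is the smallest nonnegative one, so it is the value of the power series. It persists nearby, which gives (R2).

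At this point $\psi=1/64=u-t$. Along $\zeta=1$, we find $dP/dQ=1$ and $d\psi/dQ=du/dQ=3/16$, whence (R1). Finally, $y(8/3)=3/4<1$ gives (R3). \qed

\section{Some concluding remarks}

The constant $\gamma$ is read on a single block. For Eulerian triangulations counted by vertices, we have $\sigma^2=1$, $\beta^2=1/2$ and $\mu=1/2$, so $\gamma=2^{1/4}$. For quadrangulations, $\beta^2=1/3$ gives the classical value $(8/9)^{1/4}$. On the other hand, $c_\omega$ comes from subadditivity, and we have no formula for it.

When $t_2^\circ=t_2^\bullet<1$, contracting digons turns hypermaps into maps with antiferromagnetic Ising spins on their faces (see for instance \cite{BCE26}). This changes neither the vertices nor the graph distance, so Corollary \ref{cor:examples} applies to these models for any bounded degrees and any magnetic field. The ferromagnetic critical point does not correspond to a probability measure on hypermaps, and it lies outside our theorems.

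Finally, we have only treated the sphere. The formula of \cite{BEL26} presents an accessibly pointed hypermap as a sequence of slices, and \cite{Lej26} reduces general $k$-alternating hypermaps to accessibly pointed ones. It is natural to expect that these decompositions, combined with Proposition \ref{prop:lln}, lead to the Brownian disk when the mixed boundary has length of order $\sqrt n$. We leave this question open.

\end{document}
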